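# Prime twists of a genus one quartic and the second Cassels–Tate pairing

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $d=\pm p$ with $p$ prime, and consider the curve
$$H^d:\ dy^2=(x^2-x-3)(x^2+2x-12),$$
whose Jacobian is $E^d: y^2=x(x+d)(x+27d)$. Let $\mathcal S$ be the set of $d$ with $H^d(\mathbb Q)\neq\emptyset$. For each $d\in\mathcal S$ there are infinitely many rational Diophantine $D(d)$-quintuples [Ka]. Let $\underline\delta$ and $\overline\delta$ be the lower and upper limits of $\#\{d\in\mathcal S:|d|<X\}/2\pi(X)$. All densities are normalised in this way.

**Previous results.** Kazalicki [Ka] assumed

- (K1) the parity conjecture for these twists, and
- (K2) that 100% of them have rank at most 1.

He proved
$$\frac{344}{2048}=\frac{43}{256}\le\underline\delta\le\overline\delta\le\frac{46}{256}=\frac{368}{2048}.$$
The gap comes from twists whose Cassels–Tate pairing vanishes on the 2-Selmer group, and he asked what can be said about those. I know of no later improvement of these constants. The later papers [No, BM] concern general quadratic twists, among which the prime twists are negligible.

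By Monsky's 2-parity theorem [Mo], (K1) implies

- (P) if $\mathrm{Sel}_{2^\infty}(E^d)$ has corank 1, then $E^d(\mathbb Q)$ has rank 1.

Statement (P) also follows from the 2-converse theorem announced by OpenAI in 2026 [OA]: an elliptic curve over $\mathbb Q$ with a rational point of order 2 and $2^\infty$-Selmer corank at most 1 has finite Ш. I have not checked that proof, so I keep (P) as an explicit hypothesis.

**Theorem 1.**

(a) *Under Kazalicki's hypotheses (K1) and (K2),*
$$\frac{347}{2048}\le\underline\delta\le\overline\delta\le\frac{350}{2048}.$$

(b) *The lower bound needs only (P). Given the 2-converse theorem, it therefore needs no conjecture.*

(c) *Unconditionally, $\overline\delta\le 478/2048$, and the $d\in\mathcal S$ for which $E^d$ has root number $-1$ have upper density at most $350/2048$.*

Both bounds improve, and the gap shrinks by a factor of 8. The everywhere locally soluble $H^d$ have density $1/2$, so (c) shows unconditionally that more than 53% of them violate the Hasse principle. The existence and exact value of the density of $\mathcal S$ remain open.

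Theorem 1 rests on two new unconditional results.

- **Theorem 2** (§2) gives equidistribution of the *second* Cassels–Tate pairing, which governs 8-Selmer groups, for prime twists of any elliptic curve with full rational 2-torsion.
- **Theorem 3** (§4) shows that every nonempty product of Jacobi–Kubota symbols in a multiquadratic field of any degree oscillates over primes. We need degree 16.

Such symbols go back to Friedlander–Iwaniec [FI] and to the spins of [FIMR]. Unconditional oscillation was known for particular symbols in fields of small degree, for example [FI, FIMR, Mi, Ko]. The joint distribution results of Koymans and Milovic [KM1, KM2] assume a conjecture on short character sums. They include an application to $x^2-2py^2=-1$ that is the model for Theorem 1, and one to the congruent number curve.

We avoid that conjecture. Along any line our symbol is a character sum. Using many directions, we cover the region almost evenly by lines whose modulus has only small prime factors, and on those lines short character sums can be bounded.

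## 2. Selmer groups of prime twists

In §§2 and 5, $E/\mathbb Q$ is any elliptic curve with $M=E[2]\subset E(\mathbb Q)$. Write $e$ for the Weil pairing with values in $\mathbb F_2$, $\kappa$ for the Kummer map, and $\chi_a$ for the $\mathbb F_2$-valued character of $\mathbb Q(\sqrt a)$. Let $S_0$ consist of $2$, $\infty$ and the bad primes. Let $G_{S_0}$ be the Galois group of the maximal extension unramified outside $S_0$, and $K_0$ its maximal multiquadratic subfield.

A *family* $\mathcal F$ is the set of all $d=\pm p$, $p\notin S_0$, with a given image in $\prod_{v\in S_0}\mathbb Q_v^\times/\mathbb Q_v^{\times2}$. Equivalently, we fix the sign of $d$ and the Frobenius of $p$ in $K_0$.

The three points of order 2 on $E^d$ have Kummer images ramified at $p$. So the local Kummer image at $p$ is $\kappa(E^d[2])$, and it is a complement to the unramified classes. Hence
$$\mathrm{Sel}_2(E^d)=V\oplus\kappa(E^d[2]),$$
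where $V\subset\mathrm{Hom}(G_{S_0},M)$ consists of the classes that satisfy the local conditions at $S_0$ and are trivial at $p$. The space $V$ depends only on $\mathcal F$.

We use the following standard facts about the Cassels–Tate pairing [Ca; PS, §12]. Let $C_1^d$ be its restriction to $V$. The radical $V_2^d$ of $C_1^d$ consists of the classes that lift to $\mathrm{Sel}_4$. For $x,y\in V_2^d$ put $C_2^d(x,y)=\langle z,y\rangle$, where $z\in\mathrm{Sel}_4$ lifts $x$. Both forms are alternating and $\mathbb F_2$-valued. Let $V_3^d$ be the radical of $C_2^d$. Then:

- $V\cap\kappa(E^d(\mathbb Q))$ has dimension $\operatorname{rank}E^d(\mathbb Q)$ and lies in $V_3^d$;
- the corank of $\mathrm{Sel}_{2^\infty}(E^d)$ is at most $\dim V_3^d$, and both have the parity of $\dim V$.

For an elliptic curve $B$ and cocycles $z,y$ representing elements of $\mathrm{Sel}_{2^j}(B)$ and $\mathrm{Sel}_2(B)$,
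$$\langle z,y\rangle=\sum_v\mathrm{inv}_v\big((\tilde z-k_v)\cup y-\epsilon\big).\tag{2.1}$$
Here $\tilde z$ is a cochain with $2\tilde z=z$, the $k_v$ are local Kummer cocycles with $2k_v=z$, and $\partial\epsilon=\partial\tilde z\cup y$. If $\tilde z$ is a cocycle we take $\epsilon=0$.

For $\tau=\sum x_i\wedge y_i\in\wedge^2V$, define a function on $G_{S_0}$ by
$$Q_\tau(\sigma)=\sum_i e(x_i(\sigma),y_i(\sigma)).$$

**Theorem 2.** *Let $C$ be an alternating form on $V$ with radical $R$, and let $\tau\in\wedge^2R$ satisfy $Q_\tau\ne0$. Then*
$$\sum_{d\in\mathcal F,\ |d|<X,\ C_1^d=C}(-1)^{C_2^d(\tau)}=o(\pi(X)).$$

The proof is in §5. The first pairing is controlled by Smith's governing fields [Sm, §3], which we need in the following form.

**Lemma 2.1.** *Let $m>0$ be squarefree and a square at all places of $S_0$. Let $B/\mathbb Q$ be an elliptic curve with good reduction outside $S_0$ and $m$, and with $B[2]$ unramified outside $S_0$. Let $x,y$ be cocycles on $G_{S_0}$ representing elements of $\mathrm{Sel}_2(B)$. Then $x\cup y=\partial\Gamma$ for some $\Gamma:G_{S_0}\to\mathbb F_2$. If each prime $\ell\mid m$ has a Frobenius $F_\ell$ with $x(F_\ell)=y(F_\ell)=0$, then $x,y\in\mathrm{Sel}_2(B^m)$ and, for any such $\Gamma$,*
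$$\langle x,y\rangle_{B^m}=\langle x,y\rangle_B+\sum_{\ell\mid m}\Gamma(F_\ell).$$

*Proof.* The class of $x\cup y$ is locally trivial, and $H^2(G_{S_0},\mathbb F_2)$ injects into the sum of the local Brauer groups. So $\Gamma$ exists. The local conditions of $B$ and $B^m$ differ only at primes dividing $m$, where $x$ and $y$ vanish.

Lift $x$ to $\tilde x$ by a set-theoretic section of $B[4]\to B[2]$. Twisting adds $\chi_m\cup x$ to $\partial\tilde x$, so in (2.1) we may replace $\epsilon$ by $\epsilon+\chi_m\cup\Gamma$. The terms at $S_0$ do not change. The term at $\ell\mid m$ changes by $\mathrm{inv}_\ell(\chi_m\cup\Gamma)=\Gamma(F_\ell)$. Every other term changes by the invariant of an unramified class, which is zero. ∎

If $x$, $y$ and $B[2]$ become trivial over a Galois extension $N$, then
$$\Gamma(\sigma\nu)=\Gamma(\sigma)+\Gamma(\nu)\quad\text{for all }\nu\text{ fixing }N.\tag{2.2}$$

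**Corollary 2.2.** *If $Q_\tau\neq0$, then $C_1^d(\tau)$ takes each value for half of the $d\in\mathcal F$.*

*Proof.* Fix $d_0\in\mathcal F$ and take $B=E^{d_0}$, $m=dd_0$. Then $C_1^d(\tau)=\text{const}+\Gamma(F_p)$, where $\partial\Gamma=\sum x_i\cup y_i$. We have $\Gamma(\sigma^2)=Q_\tau(\sigma)$, and $\sigma^2$ fixes $K_0$. By (2.2), $\Gamma$ takes both values equally often above each element of $\mathrm{Gal}(K_0/\mathbb Q)$. Apply Chebotarev's theorem. ∎

## 3. Smooth values of linear maps

Let $k$ be a number field of degree $m$, and identify $O_k$ with $\mathbb Z^m$. Throughout, $T\to\infty$. For fixed $0<\eta<1$, let $s_\eta$ be the indicator function of the nonzero $x\in O_k$ all of whose prime ideal factors have norm at most $T^\eta$. It is completely multiplicative. Put $f=s_\eta-\rho(m/\eta)$, where $\rho$ is Dickman's function.

For a real function $F$ on a finite abelian group $\mathbb G$ and multisets $Q_i\subset \mathbb G$, put
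$$\|F\|_{Q_1,\dots,Q_s}^{2^s}=\mathbb E_{x\in\mathbb G}\,\mathbb E_{h_i^0,h_i^1\in Q_i}\prod_{\omega\in\{0,1\}^s}F\Big(x+\sum_ih_i^{\omega_i}\Big).$$
This is the Gowers norm $U^s$ when every $Q_i=\mathbb G$. We use the standard consequence of Cauchy–Schwarz that, if $|\phi_i|\le1$ and $\phi_i(h_1,\dots,h_s)$ does not depend on $h_i$, then for real $\Phi$
$$\Big|\mathbb E_h\,\Phi(h)\prod_i\phi_i(h)\Big|^{2^s}\le\mathbb E_{h^0,h^1}\prod_\omega \Phi(h_1^{\omega_1},\dots,h_s^{\omega_s}).\tag{CS}$$

We quote two theorems. Let $\tilde N$ be the least prime greater than $3N$, and put $\mathbb G_N=(\mathbb Z/\tilde N)^m$.

**Sun** [Su, Theorem 1.10]. *Given $k$ with an integral basis, $s\geq2$ and $\varepsilon>0$, there are $Q,R$ with the following property. For all large $N$, uniformly over multiplicative $\chi:O_k\to\mathbb C$ with $|\chi|\le1$, one can write $\chi1_{[1,N]^m}=\chi_{\rm st}+\chi_{\rm un}$ on $\mathbb G_N$ with $\|\chi_{\rm un}\|_{U^s}\le\varepsilon$ and $|\chi_{\rm st}|\le1$, where $\chi_{\rm st}$ changes by at most $R/N$ under translation by $Q$ times a basis vector.*

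A *progression* of rank $r$ is a multiset $Q=\{\sum_{i\le r} t_iv_i:|t_i|\le L_i\}$. Its dilate $cQ$ has $cL_i$ in place of $L_i$.

**Tao–Ziegler** [TZ, Theorem 1.24]. *Given $s,r$ and $\delta>0$, there is $\delta'>0$ with the following property. Let $|F|\le1$, and let $Q_{a,i}$ ($a$ in a finite set, $i\le s$) be progressions of rank at most $r$. If $\mathbb E_a\|F\|_{(Q_{a,i})_i}\ge\delta$, then $\mathbb E_{a,b}\|F\|_{(\delta'Q_{a,i}+\delta'Q_{b,j})_{i,j}}\ge\delta'$.*

**Lemma 3.1.** *For fixed $c>0$ and $s\ge2$, and $N=\lceil cT\rceil$, we have $\|f1_{[-N,N]^m}\|_{U^s(\mathbb G_N)}\to0$.*

*Proof.* We first show that $f$ has mean $o(1)$ on the intersection of $T\mathcal B$ with a residue class, for a fixed box $\mathcal B$ and a fixed modulus. For $x\ne0$ we have $s_\eta(x)=\sum_{\mathfrak d\mid x}\mu(\mathfrak d)$, summed over ideals whose prime factors all have norm greater than $T^\eta$. Only ideals with $N\mathfrak d\ll T^m$ occur.

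The proportion of nonzero $x$ divisible by $\mathfrak d$ is always $O(1/N\mathfrak d)$. It is $(1+o(1))/N\mathfrak d$ uniformly for $N\mathfrak d\le T^m/\log T$. By the prime ideal theorem the larger $\mathfrak d$ contribute $o(1)$, and the mean of $s_\eta$ tends to
$$\sum_{j\ge0}\frac{(-1)^j}{j!}\int_{t_i\ge\eta,\ \sum t_i\le m}\frac{dt_1\cdots dt_j}{t_1\cdots t_j}=\rho(m/\eta).$$

By changing signs of basis vectors, it suffices to treat $F=f1_{[1,N]^m}$. Sun's theorem for $s_\eta$ and for $1$ gives $F=F_{\rm st}+F_{\rm un}$ with $\|F_{\rm un}\|_{U^s}\le2\varepsilon$, and we may take both parts real.

The dual function $\mathcal D(x)=\mathbb E_h\prod_{\omega\ne0}F_{\rm st}(x+\omega\cdot h)$ is bounded and changes by $O(1/N)$ under the same translations. So it is nearly constant on residue classes mod $Q$ in small boxes, and the first part gives $\mathbb E\,F\mathcal D\to0$. By the Gowers–Cauchy–Schwarz inequality,
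$$\|F_{\rm st}\|_{U^s}^{2^s}=\mathbb E\,F_{\rm st}\mathcal D\le o(1)+2\varepsilon\|F_{\rm st}\|_{U^s}^{2^s-1}.$$
Hence $\limsup\|F\|_{U^s}\le4\varepsilon$. ∎

The next proof combines the Daboussi–Kátai use of small primes with concatenation. Green and Sawhney [GS] use concatenation in a related way.

**Proposition 3.2.** *Fix a linear map $\psi:\mathbb Z^n\to O_k$ with finite cokernel, vectors $e_1,\dots,e_s\in\mathbb Z^n\setminus\ker\psi$, a box $\mathcal B$ and a residue class mod $q$. Let $\mathcal C_T$ be the part of that class in $T\mathcal B$. If $|\phi_i|\le1$ and $\phi_i$ is invariant under translation by $e_i$, then, uniformly in the $\phi_i$,*
$$\mathbb E_{\alpha\in\mathcal C_T}f(\psi\alpha)\prod_i\phi_i(\alpha)\to0.$$

*Proof.* We may assume $s\ge2$ and $e_i\in q\mathbb Z^n$. Call the summand $\Phi$, and suppose $|\mathbb E\Phi|\ge\delta$ along a sequence of $T$. Constants below are independent of $T$, and also of the parameter $P$ unless indicated.

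For each principal prime ideal of degree one prime to $q\cdot\#\operatorname{coker}\psi$, choose a generator $\varpi$ with all conjugates of size $\asymp N\varpi^{1/m}$. The events $\varpi\mid\psi\alpha$ are asymptotically independent, with probabilities $1/N\varpi$. For any fixed finite set of $\varpi$, Bessel's inequality gives
$$\sum_\varpi\frac1{N\varpi}\big|\mathbb E_{\alpha:\,\varpi\mid\psi\alpha}\Phi-\mathbb E\Phi\big|^2\le1+o(1).$$
The series $\sum1/N\varpi$ diverges. So there are arbitrarily large $P$ with a set $I$ of $\gg P/\log P$ elements $\varpi$, of norm in $(P,2P]$, such that along a subsequence of $T$
$$|\mathbb E_{\alpha:\,\varpi\mid\psi\alpha}\Phi|\ge\delta/2\qquad(\varpi\in I).$$

For large $T$ we have $f(\psi\alpha)=f(\psi\alpha/\varpi)$ in this average. Translate $\alpha$ by $N\varpi\sum t_ie_i$ with $|t_i|\le c_0T/P$. For small $c_0$ this changes the average by at most $\delta/4$. Now apply (CS) in the $t_i$ to remove the $\phi_i$.

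Let $N=\lceil CTP^{-1/m}\rceil$ with $C$ large, and let $F=f1_{[-N,N]^m}$ on $\mathbb G_N$. Each value of $\psi\alpha/\varpi$ has probability $O(P/T^m)=O(1/|\mathbb G_N|)$, and the right side of (CS) is nonnegative. We obtain $\|F\|_{(Q_{\varpi,i})_i}\ge c_1>0$ for $\varpi\in I$, where
$$Q_{\varpi,i}=\{t\,v_{\varpi,i}:|t|\le c_0T/P\},\qquad v_{\varpi,i}=\psi(e_i)N\varpi/\varpi.$$
Let $r\ge m$ be a power of 2. Applying the Tao–Ziegler theorem $\log_2r$ times gives
$$\mathbb E_{\varpi_1,\dots,\varpi_r\in I}\ \|F\|_{(c_2Q_{\varpi_1,i_1}+\dots+c_2Q_{\varpi_r,i_r})_{i_1,\dots,i_r}}\ge c_3>0.\tag{3.1}$$

If $v_{\varpi,i}$ lies in a given proper $\mathbb Q$-subspace of $k$, then $\varpi$ is a zero of a nonzero polynomial of degree $m-1$. This allows $O(P^{1-1/m})$ values of $\varpi$. Choosing the $\varpi_j$ successively, we see that for all but a proportion $O(P^{-1/m}\log P)$ of the tuples, every list $v_{\varpi_1,i_1},\dots,v_{\varpi_r,i_r}$ spans $k$. Fix $P$ so large that this proportion is less than $c_3/2$.

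For the remaining tuples, each progression in (3.1) has density $O_P(1)$ with respect to uniform measure on $\mathbb G_N$. In the definition of the norm, fix $x$ and the $h_i^0$, treat these densities as bounded weights, and apply (CS) in the $h_i^1$. With $s'=s^r$, the $2^{s'}$-th power of the norm is then $O_P(\|F\|_{U^{s'}})$. This tends to 0 by Lemma 3.1, contradicting (3.1). ∎

Replacing one factor at a time by its mean gives the following. For $k_i=\mathbb Q$ it is due to Lachand [La].

**Corollary 3.3.** *Let $\psi_i:\mathbb Z^n\to O_{k_i}$ be finitely many linear maps with finite cokernels and distinct kernels, where all $k_i$ have degree $m$. Then*
$$\mathbb E_{\alpha\in\mathcal C_T}\prod_i s_{\eta_i}(\psi_i\alpha)\to\prod_i\rho(m/\eta_i).$$

## 4. Products of Jacobi–Kubota symbols

Let $K$ be a multiquadratic field of degree $n\ge2$ with Galois group $G$. Let $S$ be a finite set of places of $\mathbb Q$ containing $2$, $\infty$ and the ramified primes. For $g\ne1$ let $K^g$ be the fixed field, and choose a squarefree integer $D_g$ with $K=K^g(\sqrt{D_g})$. Write $\alpha=a_g(\alpha)+b_g(\alpha)\sqrt{D_g}$ with $a_g,b_g\in K^g$.

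For $\alpha\in O_{K,S}$ with $b_g(\alpha)\neq0$, and for $\Sigma\subset G\setminus\{1\}$, put
$$J_g(\alpha)=\prod_{w\nmid S,\ w\mid b_g(\alpha)}\Big(\frac{a_g(\alpha)}w\Big)^{w(b_g(\alpha))},\qquad J_\Sigma=\prod_{g\in\Sigma}J_g.$$
Here $w$ runs over primes of $K^g$. An *$S$-prime* is a generator of a degree one prime ideal of $O_{K,S}$. On $S$-primes, $J_g=\pm1$.

A *cell* is a set $\mathcal C_T=T\mathcal B\cap(\alpha_*+qO_K)$, where $\mathcal B\subset K\otimes\mathbb R$ is a closed box and the primes dividing $q$ are those of $S$. We require that, at every place above $S$, the functions $\alpha$ and $b_g(\alpha)$ do not vanish on $\mathcal B$ or on the closure of the residue class, and have constant square classes and valuations there. Cells exhaust everything outside a set of measure zero.

By Hecke's equidistribution theorem (see [Mit]), $S$-primes with a given $S$-part are equidistributed in boxes and admissible residue classes. A cell contains
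$$\sim|\mathcal C_T|/(\varkappa_S\,n\log T)\tag{4.1}$$
of them, where $\varkappa_S$ is the residue at 1 of $\zeta_K$ with the Euler factors above $S$ removed.

**Theorem 3.** *For every nonempty $\Sigma\subset G\setminus\{1\}$ and every cell,*
$$\sum_{S\text{-primes }\alpha\in\mathcal C_T}J_\Sigma(\alpha)=o(T^n/\log T).$$

We need a twisted multiplicativity law like the one in [FI].

**Lemma 4.1.** *Let $\alpha,\beta\in O_{K,S}$, with $\alpha\beta$ coprime to $g(\alpha\beta)$. Suppose the values $b,b',b''$ of $b_g$ at $\alpha,\beta,\alpha\beta$ are nonzero, and put $\nu=\beta\, g\beta$. Then*
$$J_g(\alpha\beta)=J_g(\alpha)J_g(\beta)\Big(\frac{-2\sqrt{D_g}\,g(\alpha\beta)}{\beta O_{K,S}}\Big)\prod_{w\mid S}\Delta_w,\qquad\Delta_w=(b,b')_w\,(b'',-bb'\nu)_w.$$

*Proof.* Let $a,a',a''$ be the values of $a_g$. Then $b''=ab'+a'b$ and $b'a''=a'b''-b\nu$. Let $w\nmid S$. By coprimality, $w$ divides at most one member of each pair $(a,b)$, $(a',b')$, $(a'',b'')$, and $w\mid\nu$ forces $w\nmid b'b''$. We claim that $\Delta_w$ is $(b''/w)^{w(\nu)}$ times the product of the $w$-factors of the three symbols $J_g$.

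- If $w\nmid bb'b''$, this is clear.
- If $w$ divides only $b$, use $b''\equiv ab'$. If it divides only $b'$, use $b''\equiv a'b$.
- If $w$ divides only $b''$, use $-bb'\nu\equiv b'^2a''$.
- Otherwise $w$ divides all three. Then $a,a'$ are units, $\nu$ is a local square, and $a''\equiv aa'$. The Steinberg relation $(ab'/b'',a'b/b'')_w=1$ expands to $\Delta_w=(a,b)_w(a',b')_w(aa',b'')_w$.

Now apply Hilbert reciprocity. The product of the $(b''/w)^{w(\nu)}$ is $(b''/\beta O_{K,S})$, and $2\sqrt{D_g}\,b''\equiv-g(\alpha\beta)\pmod\beta$. ∎

The next lemma is the $q$-analogue of van der Corput's method (Heath-Brown; Graham–Ringrose [GR]).

**Lemma 4.2.** *Let $\ell\in(T^{1/8},T^{1/4}]$ be prime. Let $\phi_1,\dots,\phi_r$ be 1-bounded functions on $\mathbb Z$ with periods $q_i\le T^{1/2}$ prime to $\ell$. Over any interval of length $O(T)$,*
$$\sum_t\Big(\frac{t+a}\ell\Big)\prod_i\phi_i(t)\ll_rT^{1-2^{-r-4}}.$$

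*Proof.* Shift $t$ by $\sum q_ih_i$ with $0\le h_i<\ell$, at a cost $O_r(T^{3/4})$. By (CS), the average over $h$ is at most the $U^r(\mathbb Z/\ell)$ norm of the Legendre symbol. By Weil's bound this is $O_r(\ell^{-2^{-r-1}})$. ∎

### Proof of Theorem 3

Write $J=J_\Sigma$ and fix a small $\varepsilon>0$. Constants in bounds that involve only $\varepsilon$ depend only on $K$. Constants in bounds that involve $T$ may depend on all fixed data.

**Step 0: choice of directions.** Choose $\vartheta\in O_K$ generating $K$, and put $\gamma_j=\vartheta+j$ for $1\le j\le L=\lceil\varepsilon^{-4}\rceil$.

Enlarge $S$ so that it contains all primes up to $\varepsilon^{-16}$, the $\gamma_j$ are $S$-units, and the primes above $S$ generate the class group. This changes $J$ by finitely many local factors, each locally constant where the $b_g$ do not vanish. By Hecke's theorem, all but an arbitrarily small proportion of the primes in the old cell lie in finitely many disjoint new cells on which these factors are constant and $\alpha$ is a unit at the new places. So it suffices to show, for the new $S$ and every cell, that the mean of $J$ over $S$-primes is $O(\varepsilon)+o(1)$.

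Call $\alpha$ *rough* if $N\alpha$ has no prime factor $\ell<T^\varepsilon$ outside $S$. Put
$$\Pi=\prod_{\ell<T^\varepsilon,\ \ell\notin S}\ \prod_{\mathfrak l\mid\ell}\Big(1-\frac1{N\mathfrak l}\Big),\qquad R=\Pi^{-1}1_{\rm rough}.$$
Let $\mathbb E$ denote the mean over $\mathcal C_T$. By Mertens' theorem and (4.1), $\Pi|\mathcal C_T|$ is eventually at most $n/\varepsilon$ times the number of $S$-primes in the cell. It is therefore enough to show that the rough non-primes contribute $O(T^{n-c})$ to $\sum J$ for some $c>0$, and that
$$\mathbb E\,RJ=O(\varepsilon^2)+o(1).\tag{4.2}$$

**Step 1: rough non-primes.** Only $O(T^{n-\varepsilon})$ elements of the cell have $\ell^2\mid N\alpha$ for some prime $\ell\ge T^\varepsilon$. We may add or discard these freely.

Consider the other rough $\alpha$ with exactly $i\ge2$ prime factors outside $S$; here $i$ is bounded. Count each with weight $1/i$ for each such factor $\mathfrak p$. For every $\mathfrak p$ fix a generator $\beta\in O_K$ of $\mathfrak pO_{K,S}$ with bounded $S$-part and all conjugates of size $\asymp N\mathfrak p^{1/n}$. Then $\alpha=\beta\beta'$, with $\beta'$ in a fixed fractional ideal. Split dyadically, so that the conjugates of $\beta$ and $\beta'$ have sizes $\asymp B$ and $\asymp B'$, where $BB'\asymp T$ and $B,B'\gg T^{\varepsilon/n}$.

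The square classes of $b_g(\beta\beta')$ above $S$ are constant on the cell. Divide the $\beta$ and the $\beta'$ into finitely many sets according to residue classes and the square classes in Lemma 4.1. We are left with sums
$$\sum_{\beta\beta'\in T\mathcal B}A(\mathfrak p)A'(\beta')\chi_{\mathfrak p}(\beta'),\qquad\chi_{\mathfrak p}(\xi)=\prod_{g\in\Sigma}\Big(\frac\xi{g\mathfrak p}\Big),\qquad|A|,|A'|\le1.$$

First bound such a sum $Z$ without the condition $\beta\beta'\in T\mathcal B$. Fix $r$, depending on $\varepsilon$, with $Y=B'^r\ge T^{3n+1}$. Apply Hölder's inequality in $\mathfrak p$, collect the products $\xi=\beta'_1\cdots\beta'_r$ using the divisor bound, and apply Cauchy–Schwarz in $\xi$. This gives
$$|Z|^r\ll B^{n(r-1)}T^{o(1)}Y^{n/2}\Big(\sum_{\mathfrak p,\mathfrak p'}\Big|\sum_\xi\chi_{\mathfrak p}\chi_{\mathfrak p'}(\xi)\Big|\Big)^{1/2},$$
where $\xi$ runs over a fixed lattice in a cube of side $O(Y)$. If $N\mathfrak p\ne N\mathfrak p'$, the character is nonprincipal modulo $N\mathfrak p\,N\mathfrak p'$, so the inner sum is $O(B^{2n}Y^{n-1})$. The double sum is therefore $O(B^nY^n)$, and $Z\ll T^{n+o(1)}B^{-n/2r}\ll T^{n-c'}$ for some $c'>0$.

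To restore the condition, cut the ranges of $\beta$ and $\beta'$ into cubes of relative side $T^{-c''}$, where $c''=c'/(2n+1)$. There are $O(T^{2nc''})$ pairs of cubes. Pairs whose product meets the boundary of $T\mathcal B$ involve only $\alpha$ within $O(T^{1-c''})$ of that boundary, and contribute $O(T^{n-c''})$. The bound for $Z$ handles the other pairs. Summing over the dyadic ranges gives the required power saving.

**Step 2: good lines.** For $g\in\Sigma$ put
$$\psi_{g,j}(\alpha)=2D_g\,b_g(\alpha\cdot g\gamma_j)\in O_{K^g}.$$
This linear map has finite cokernel, and its kernel is $\gamma_jK^g\cap O_K$. These kernels are distinct, since $\gamma_j/\gamma_{j'}$ generates $K$ for $j\ne j'$. Define
$$F_j(\alpha)=\prod_{g\in\Sigma}(s_{1/4}-s_{1/8})(\psi_{g,j}\alpha)\in\{0,1\},$$
and put $\mu=(\rho(2n)-\rho(4n))^{|\Sigma|}>0$ and $\Phi_j=F_j/\mu-1$. The function $F_j$ is invariant under translation by $\gamma_j$. By Corollary 3.3,
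$$\mathbb E\,\Phi_j\Phi_{j'}\to0\qquad(j\ne j').\tag{4.3}$$

**Step 3: cancellation on good lines.** Put $r=2n^2+1$ and $\theta=2^{-r-4}/3$. We show that
$$\mathbb E\,RJF_j=O(e^{-\theta/\varepsilon})+o(1).\tag{4.4}$$

The cell is covered by $O(T^{n-1})$ lines $\alpha+tq\gamma_j$, each meeting it in an interval of $O(T)$ values of $t$. Consider a line with $F_j=1$. Apply Lemma 4.1 with the $S$-unit $\beta=g\gamma_j$. Here $b'$ and $b''$ are constant on the line, and the square classes of $b$ are constant on the cell. So at rough points not discarded in Step 1,
$$J(\alpha+tq\gamma_j)=\pm\prod_{g\in\Sigma}\Big(\frac{a_g(\alpha\, g\gamma_j)+tq\,\gamma_j\,g\gamma_j}{\psi_{g,j}(\alpha)O_{K^g,S}}\Big),\tag{4.5}$$
with a sign depending only on the line. We use the right side in place of $J$ on the whole line.

The polynomial $\Psi=\prod_{g\in\Sigma}N_{K^g/\mathbb Q}\psi_{g,j}$ is squarefree, because its linear factors involve distinct pairs of conjugates of $\alpha$. So it has $O(\ell^{2n-2})$ zeros mod $\ell^2$. Discard the lines on which $\ell^2\mid\Psi$ for some prime $\ell\in(T^{1/(4n)},T^{1/4}]$. They contain $O(T^{n-1/(4n)})$ points of the cell.

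On a remaining line, some prime ideal of norm in $(T^{1/8},T^{1/4}]$ divides one of the $\psi_{g,j}(\alpha)$. The rational prime $\ell$ below it divides $\Psi$ exactly once. So the ideal has norm $\ell$, and the part of (4.5) above $\ell$ is $\pm\big(\frac{t+a}\ell\big)$ for some $a$.

The part of (4.5) above any other prime $\ell'\mid\Psi$ has period $\ell'\le T^{1/4}$. Since $|\Psi|\le T^{n^2/2}$, these primes can be grouped into $r$ products, each at most $T^{1/2}$. By Lemma 4.2, the sum of (4.5) over the $t$ in any residue class of modulus at most $T^\theta$ is $O(T^{1-3\theta})$.

The fundamental lemma of the sieve [IK, Lemma 6.3] provides weights $|\lambda_m|\le1$, supported on $m\le T^\theta$, such that
$$\mathbb E\Big|1_{\rm rough}-\sum_{m\mid N\alpha}\lambda_m\Big|\le(O(e^{-\theta/\varepsilon})+o(1))\,\Pi.$$
With these weights in place of $1_{\rm rough}$, each line contributes $O(T^{2\theta}\cdot T^{1-3\theta})$. This proves (4.4).

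**Step 4: good lines cover the rough points evenly.** Let $j\ne j'$. Shift $\alpha$ by $q(t\gamma_j+t'\gamma_{j'})$ with $1\le t,t'\le T^{1/2}$, and apply (CS):
$$|\mathbb E\,(R-1)\Phi_j\Phi_{j'}|^4\ll\mathbb E_{\alpha,t_0,t_1,t_0',t_1'}\prod_{a,b\in\{0,1\}}(R-1)\big(\alpha+q(t_a\gamma_j+t_b'\gamma_{j'})\big)+o(1).$$

Let $\ell\notin S$, and let the variables be uniform mod $\ell$. Each of the four points is then uniform. The probability that two given points both have norm divisible by $\ell$ is at most $n^2/\ell^2$. Indeed, given the first point, the norm of the second is a polynomial of degree $n$ with unit leading coefficient in an independent variable. So for any subset of the four points, the local sieve density is the product of the individual densities times $1+O(\ell^{-2})$.

Apply the fundamental lemma with level $T^{1/10}$ and dimension at most $4n$. The mean of the product of $R$ over any subset of the four points is $1+O(e^{-1/(10\varepsilon)}+\varepsilon^{16})+o(1)$. Expanding the product above, we find
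$$\mathbb E(R-1)\Phi_j\Phi_{j'}=O(\varepsilon^4)+o(1).$$
Also $\mathbb E R=O(1)$. With (4.3), the average $\bar\Phi=L^{-1}\sum_j\Phi_j$ therefore satisfies
$$\mathbb E\,R\bar\Phi^2=O(L^{-1}+\varepsilon^4)+o(1),\qquad\text{so}\qquad\mathbb E\,R|\bar\Phi|=O(\varepsilon^2)+o(1).$$
Since $1=(\mu L)^{-1}\sum_jF_j-\bar\Phi$, this and (4.4) give (4.2). ∎

## 5. The second pairing is a product of Jacobi–Kubota symbols

Return to §2. Let $K$ be the field cut out by $V$, so that $V\subset\mathrm{Hom}(G,M)$. For $d\in\mathcal F$, the prime $|d|$ splits completely in $K$. Take $S\supset S_0$ such that the primes above $S$ generate the class group of $K$.

For an $S$-prime $\alpha$ above $p$, put $d(\alpha)=\pm p$, with the sign of $\mathcal F$. Fix an $S$-prime $\alpha_0$ with $d_0=d(\alpha_0)\in\mathcal F$. Consider the $S$-primes $\alpha$ such that
$$\alpha=\alpha_0\beta_v^2\quad\text{with }\beta_v\in(K\otimes\mathbb Q_v)^\times,\text{ for all }v\in S.\tag{5.1}$$
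For these, $d(\alpha)/d_0\equiv N(\alpha/\alpha_0)$ modulo squares, so $d(\alpha)\in\mathcal F$.

Let $W_v$ be the $\mathbb Q_v$-variety of those $\beta\in\mathrm{Res}_{K/\mathbb Q}\mathbb G_m$ for which every $b_g(\alpha_0\beta^2)$ is invertible. Then $\beta_v\in W_v(\mathbb Q_v)$.

**Proposition 5.1.** *For $\alpha$ as in (5.1), we have $C_1^{d(\alpha)}=C_1^{d_0}$. Let $x,y$ lie in the radical of this form, and put $\Sigma=\{g:e(x(g),y(g))=1\}$. There are locally constant functions $\lambda_v:W_v(\mathbb Q_v)\to\{\pm1\}$, independent of $\alpha$, such that*
$$(-1)^{C_2^{d(\alpha)}(x,y)}=J_\Sigma(\alpha)\prod_{v\in S}\lambda_v(\beta_v).$$

*Proof.* We realise the pairing and the symbol as values of degree 3 étale cohomology classes, and compare residues. Coefficients are $\mathbb F_2$ unless shown.

Let $O=\operatorname{Spec}\mathbb Z[1/S]$, and let $\mathbb A$ be the affine $n$-space over $O$ with $\mathbb A(O)=O_{K,S}$. Over $O_{K,S}$ it has the coordinates $\alpha_\sigma=\sigma(\alpha)$, $\sigma\in G$. Let $\mathcal U$ be the torus where no coordinate vanishes, and $\mathcal X$ the open set where at most one vanishes. Write $j:\mathcal U\to\mathcal X$ for the inclusion. An $S$-prime above $p$ is a point of $\mathcal X(O)$ that leaves $\mathcal U$ exactly at $p$. Map $W=\bigsqcup_{v\in S} W_v$ to $\mathcal U$ by $\beta\mapsto\alpha_0\beta^2$.

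**Step 1: a universal lift.** Let $A$ be the twist of $E$ by the $S$-unit $N\alpha_0/d_0$. Let $\mathcal A/\mathcal U$ be the twist of $A$ by the norm function $N$. Its fibre at $\alpha$ is $E^{d(\alpha)}$.

For $x\in V$, the obstruction to lifting $x$ to $H^1(\mathcal U,\mathcal A[4])$ is the constant obstruction for $A$ plus $(N)\cup x$. The second term vanishes by the projection formula: the Kummer class $(N)$ is a corestriction from $K$, and $x|_K=0$. The constant term lies in $H^2(O,M)$. Specialising at $\alpha_0$, where $x$ is a Selmer class, shows that it is locally trivial and hence zero. So a lift $z\in H^1(\mathcal U,\mathcal A[4])$ exists.

On the geometric fundamental group of the torus, $z$ is a homomorphism to $M$. It is therefore killed by the squaring map, as is the twist. So over $W_v$ the pair $(\mathcal A,z)$ is constant, equal to $(E^{d_0},z_{\alpha_0})$ over $\mathbb Q_v$.

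Compute $C_1^{d(\alpha)}(x,y)$ for $y\in V$ by (2.1), using the lift $z_\alpha$. The term at $p$ vanishes because $y$ is trivial there. The other terms outside $S$ are unramified. The terms in $S$ do not depend on $\alpha$. This proves the first assertion.

Now let $x$ be in the radical. Then $z_{\alpha_0}$ differs from a 4-Selmer class by the image of an element of $H^1(\mathbb Z[1/Sd_0],M)$. The classes $\kappa(E^{d_0}[2])$ map to zero in $H^1(\mathbb Q,E^{d_0}[4])$, so we can choose this element in $H^1(O,M)$. After adding it to $z$, we may assume $z_{\alpha_0}\in\mathrm{Sel}_4$.

Then every $z_\alpha$ satisfies the local conditions away from $p$. At $p$, it differs from a Kummer class by the image of some $c_p\in H^1(\mathbb Q_p,M)$. Since $x$ pairs trivially with $\kappa(E^{d(\alpha)}[2])$, formula (2.1) shows that $c_p$ is orthogonal to the local Kummer image. That image is its own orthogonal complement, so it contains $c_p$. Thus $z_\alpha\in\mathrm{Sel}_4(E^{d(\alpha)})$.

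**Step 2: evaluation of classes.** Write $H^i(\mathcal X,W)$ for relative cohomology, defined by the shifted cone of $R\Gamma(\mathcal X)\to R\Gamma(W)$. Put $O_\partial=\bigsqcup_{v\in S}\operatorname{Spec}\mathbb Q_v$.

By class field theory, $H^3(O)\cong H^3(\mathbb R)$, and the sum of the invariants on $H^2(O_\partial)$ induces an isomorphism $H^3(O,O_\partial)\cong\mathbb F_2$. On classes supported at a prime $\ell\notin S$, this isomorphism is $\mathrm{inv}_\ell$ on $H^3_\ell(O)=H^2(\mathbb Q_\ell)$. (See [Mil, I.4 and II.2].) The point $\alpha$ and its lifts $\beta_v$ thus give a pullback map
$$\mathrm{ev}:H^3(\mathcal X,W)\to\mathbb F_2.$$

**Step 3: the class of the pairing.** For $v\in S$ choose a local Kummer class $k_v\in H^1(\mathbb Q_v,E^{d_0}[8])$ lifting $z_{\alpha_0}$. The liftings of the torsor $z$ to an $\mathcal A[8]$-torsor form an $M$-gerbe on $\mathcal U$, and the $k_v$ trivialise it over $W$. This defines $\omega\in H^2(\mathcal U,W;M)$.

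The boundary $\mathcal X\setminus\mathcal U$ maps to $\operatorname{Spec}O_{K,S}$, by recording which coordinate vanishes. So the torsor $y$ has a section over the boundary, and defines $\hat y\in H^1(\mathcal X,j_!M)$. The pairing $Rj_*M\otimes j_!M\to j_!\mathbb F_2\to\mathbb F_2$ gives a class
$$c=\omega\cup\hat y\in H^3(\mathcal X,W).$$

The class $z_\alpha$ lifts to some $\tilde z\in H^1(\mathbb Z[1/Sp],E^{d(\alpha)}[8])$, since the obstruction is locally trivial. So the pullback of $\omega$ is the coboundary of $(\tilde z-k_v)_v\in H^1(O_\partial,M)$. Hence
$$\mathrm{ev}(c)=\sum_{v\in S}\mathrm{inv}_v\big((\tilde z-k_v)\cup y\big)=C_2^{d(\alpha)}(x,y).$$
The last equality is (2.1), whose terms outside $S$ vanish as in Step 1.

**Step 4: the class of $J_g$.** On the finite étale cover $\mathcal X\times_O\operatorname{Spec}O_{K^g,S}$ of $\mathcal X$, the functions $a_g$ and $b_g$ have no common zero. Take the Gysin image of the Kummer class of $a_g$ from the divisor $b_g=0$, and then its trace to $\mathcal X$. The support of this class misses the image of $W$, so it defines $\xi_g\in H^3(\mathcal X,W)$.

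The pullback of $\xi_g$ by $\alpha$ is a sum over the primes $w\mid b_g(\alpha)$. The term at $w$ is $w(b_g(\alpha))$ times the quadratic character of $a_g(\alpha)$ mod $w$. Thus $(-1)^{\mathrm{ev}(\xi_g)}=J_g(\alpha)$.

**Step 5: residues.** Let $Y\subset\mathbb A$ be the locus where exactly two coordinates vanish. Purity for the smooth strata of $\mathbb A\setminus\mathcal X$ gives an exact sequence
$$H^3(O)=H^3(\mathbb A)\to H^3(\mathcal X)\to H^0(Y).$$
Every component of $Y$ has complex points, so residues may be computed over $\mathbb C$. The residue along $\alpha_\sigma=\alpha_{g\sigma}=0$ is the value on a small linking 3-sphere. This sphere meets $\mathcal U$ in $(S^1)^2\times(0,1)$.

Over $\mathbb C$, the class $\xi_g$ is the sum, over the pairs $\{\sigma,g\sigma\}$, of the pullback by $(\alpha_\sigma,\alpha_{g\sigma})$ of the generator of $H^3(\mathbb C^2\setminus0)$. So its residue is 1 at these pairs and 0 at all others.

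For $c$, the sections of $y$ at the two ends of $(S^1)^2\times(0,1)$ differ by $y(g)$. So the residue is $e(\omega[(S^1)^2],y(g))$.

Let $l_\sigma$ be the loop around $\alpha_\sigma=0$. It acts on $\mathcal A[8]$ by $-1$, and $z(l_\sigma)\in M$. A lift $\tilde g$ of $g$ to the fundamental group conjugates $l_\sigma$ to an odd power of $l_{g\sigma}$. The cocycle relation then gives
$$z(l_{g\sigma})-z(l_\sigma)=2z(\tilde g)=x(g).$$
Lift the two monodromies of $z$ to affine maps $t\mapsto u-t$ and $t\mapsto u'-t$ of $\mathcal A[8]$, where $2u=z(l_\sigma)$ and $2u'=z(l_{g\sigma})$. Their commutator is translation by $2(u-u')=x(g)$, and this is the obstruction $\omega[(S^1)^2]$. So the residue of $c$ is $e(x(g),y(g))$.

It follows that the image of $c-\sum_{g\in\Sigma}\xi_g$ in $H^3(\mathcal X)$ comes from $H^3(O)\cong H^3(\mathbb R)$. It vanishes on $W$, which has a real point, so it is zero. Hence $c-\sum_{g\in\Sigma}\xi_g$ is the coboundary of some $\zeta\in H^2(W)$. Take $\lambda_v(\beta)=(-1)^{\mathrm{inv}_v\zeta(\beta)}$, which is locally constant. ∎

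**Proof of Theorem 2.** Put $X=T^n$. Each prime $|d|$ has $n$ prime ideals above it, so we may sum over these instead. Write each uniquely as $\alpha\mathfrak c^{-1}$, where $\mathfrak c$ belongs to a fixed set of integral class representatives supported on $S$, and $\alpha$ lies in a standard fundamental cone for the units. The condition $|d|<X$ becomes $\alpha\in T\Omega_{\mathfrak c}$, with $\Omega_{\mathfrak c}$ bounded and Jordan measurable.

By Hecke's theorem, all but an arbitrarily small proportion of these $\alpha$ lie in finitely many disjoint cells, each inside some $T\Omega_{\mathfrak c}$ and with $S$-part $\mathfrak c$. By Proposition 5.1, the conditions $d(\alpha)\in\mathcal F$ and $C_1^{d(\alpha)}=C$ are constant on each cell. After refining the residue classes, we can choose the $\beta_v$ continuously, with all the $\lambda_v(\beta_v)$ constant. At $\infty$ this uses only that a box is simply connected.

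On such a cell, $(-1)^{C_2^{d(\alpha)}(\tau)}$ is a constant times $J_\Sigma(\alpha)$, where $\Sigma=\{g:Q_\tau(g)=1\}$ is nonempty. Apply Theorem 3. ∎

## 6. Proof of Theorem 1

Now $E^d:y^2=x(x+d)(x+27d)$ and $S_0=\{2,3,13,\infty\}$. Identify $H^1(\mathbb Q,M)$ with pairs of square classes, so that $\kappa(x,y)=(x+d,x)$. The 2-torsion has image $\langle(d,3),(-26,-d)\rangle$, and
$$Q_{(a,b)\wedge(a',b')}=\chi_a\chi_{b'}+\chi_b\chi_{a'}.$$

On $H^d$ put $s=y/(x^2+2x-12)$, so that $x^2-x-3=ds^2(x^2+2x-12)$. Taking the discriminant in $x$ gives the model
$$w^2=13-56ds^2+52d^2s^4.\tag{6.1}$$
By [Si, X.4.9], this is the torsor of the class $h=(13,1)$. So $d\in\mathcal S$ if and only if $h\in\kappa(E^d(\mathbb Q))$. By §2:

- if $h\notin V_3^d$, then $d\notin\mathcal S$;
- if $V_3^d=\langle h\rangle$, then the corank is 1, and (P) gives $d\in\mathcal S$.

Since $h\in V$ requires $(13/p)=1$, we assume this from now on. There remain 16 families, labelled by the sign of $d$ and by $p\bmod24$. Each has density $1/32=64/2048$.

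### The spaces $V$

Taking $s=1$ in (6.1) gives a 2-adic point for every odd $d$, and rational points for $d=\pm1$. The local Kummer images at $\infty,13,3,2$ have dimensions $1,2,2,3$, and are respectively
$$\langle(-1,-d)\rangle,\qquad\{(a,1)\},\qquad\langle(1,-1),(d,3)\rangle,\qquad\langle h,(-26,-d),(d,3)\rangle.$$
They are generated by $h$ and the torsion classes, together with a 3-adic point with $x=-1$ when $d\equiv-1\pmod3$.

So every $(a,b)\in V$ has $a\in\langle-1,2,13\rangle$ and $b\in\langle-1,3\rangle$. The condition at 2 then gives $V\subset\langle h,(-2,-d_8),(d_4,3)\rangle$, where $d_8\in\{\pm1,\pm3\}$ and $d_4\in\{\pm1\}$ are the residues of $d$ mod 8 and mod 4. Imposing the conditions at $3$, $\infty$ and $p$ gives the following generators of $V$ besides $h$.

| $p \bmod 24$ | $d=p$ | $d=-p$ |
|---|---|---|
| 1 | $(-2,-1),\ (1,3)$ | $(-2,1),\ (-1,3)$ |
| 5, 7 | none | none |
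| 11 | none | $(-2,1),\ (1,3)$ |
| 13 | $(1,3)$ | $(-1,3)$ |
| 17 | $(-2,-1)$ | $(-2,1)$ |
| 19 | $(-2,-3)$ | $(-2,1)$ |
| 23 | $(2,3)$ | $(1,3)$ |

Put $t=(-26,1)=h+(-2,1)$. By inspection, the only nonzero $\tau$ with $Q_\tau=0$ in any of these families is $h\wedge t$. We treat it with an isogeny.

### The tensor $h\wedge t$

Let $\varphi:E^d\to E'^d$ be the isogeny with kernel generated by $(0,0)$, where
$$E'^d:\ y^2=x(x^2-56dx+676d^2).$$
We have $H^1(\mathbb Q,E'[2])=\mathbb Q(\sqrt3)^\times/\text{squares}$, with Kummer map $x-d(28-6\sqrt3)$. The points $(13,143)$ and $(-26,52)$ of $E'^{-1}$ have classes
$$h'=41-6\sqrt3,\qquad t'=2-6\sqrt3,$$
and $\hat\varphi h'=h$, $\hat\varphi t'=t$.

In a basis $P_1=(0,0),P_2$ of $E'[2]$, choose cocycles
$$h'=\Gamma_hP_1+\chi_{13}P_2,\qquad t'=\Gamma_tP_1+\chi_{-26}P_2.$$
The cocycle conditions say that $\partial\Gamma_h=\chi_3\cup\chi_{13}$ and $\partial\Gamma_t=\chi_3\cup\chi_{-26}$.

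**Lemma 6.1.**

(i) *In the families $(-,11)$ and $(-,19)$, we have $C_1^d(h,t)=1$.*

(ii) *In the families $(-,1)$ and $(-,17)$, we have $C_1^d(h,t)=0$. In each, $C_2^d(h,t)$ takes each value for half of the $d$ with $C_1^d=0$.*

*Proof.* (i) This is in [Ka, §4.6]; here is a direct check. For classes in the $\varphi$-Selmer group, Cassels' formula gives $(-1)^{C_1^d(h,(-2,1))}=\prod_v(c_v,-2)_v$, where $c_v\in\mathbb Q_v^\times$ is such that $c_vh'$ is a local Kummer class of $E'^d$.

At 3 and $p$, the number $-2$ is a square. At all other places except 2 we may take $c_v=1$. Over $\mathbb Q_2$ we have $E'^d\cong E'^{-3}$, which has a point with $x=13$ and class $97-18\sqrt3$. Since
$$(41-6\sqrt3)(97-18\sqrt3)=4301-1320\sqrt3\equiv5\pmod 8,$$
we may take $c_2=5$. Finally $(5,-2)_2=-1$.

(ii) The homomorphism $(h',t',\chi_3):G_{S_0}\to E'[2]^2\rtimes\mathbb Z/2$ is surjective, because it is surjective on the Frattini quotient, where it is $(\chi_{13},\chi_{-26},\chi_3)$. Let $N$ be the field it cuts out, with $\sqrt{-1}$ adjoined. Then $N\supset K_0$.

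In the family $(-,1)$, the basis $h,t,b=(-1,3)$ of $V$ comes from rational points of $E^{-1}$. Lemma 2.1 with $B=E^{-1}$ and $m=p$ gives
$$C_1^d(h,t)=0,\qquad C_1^d(b,h)=\Gamma_h(F_p),\qquad C_1^d(b,t)=\Gamma_t(F_p).$$
So $C_1^d=0$ exactly when $p$ splits completely in $N$. In that case $h',t'\in\mathrm{Sel}_2(E'^d)$, by the same lemma.

In the family $(-,17)$, the image of Frobenius in $E'[2]^2\rtimes\mathbb Z/2$ is conjugate to $(0,0,1)$. So the family corresponds to one conjugacy class of $\mathrm{Gal}(N/\mathbb Q)$, and $h',t'$ vanish on a suitable $F_p$. At 3, both classes equal the class $p(28-6\sqrt3)$ of $(0,0)$, since all three are units congruent to $-1$ modulo $\sqrt3$. At $2$, $13$ and $\infty$, the prime $p$ is a square. So again $h',t'\in\mathrm{Sel}_2(E'^d)$. Also $C_1^d(h,t)=\langle h',\varphi t\rangle=0$.

The conditions at $\infty$ and 13 confine the $\hat\varphi$-Selmer group of $E'^d$ to $\langle3,p\rangle$, which is the image of $E^d[2]$. So $\hat\varphi$ is injective on Ш$(E'^d)$. If $2z=h$ in Ш$(E^d)$, it follows that $\varphi z=h'$. Hence, in both cases,
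$$C_2^d(h,t)=\langle z,\hat\varphi t'\rangle=\langle h',t'\rangle_{E'^d}.$$

Fix one such $d_0$ in the family. By Lemma 2.1 with $B=E'^{d_0}$, this pairing is a constant plus $\Gamma(F_p)$, where $\partial\Gamma=h'\cup t'$. Here $F_p$ is any Frobenius on which $h'$ and $t'$ vanish, that is, any Frobenius above one fixed element of $\mathrm{Gal}(N/\mathbb Q)$.

Choose $\sigma,\sigma'$ with images $(P_1,0,0)$ and $(0,P_2,0)$. Their commutator $\nu$ fixes $N$, and
$$\Gamma(\nu)=\Gamma(\sigma\sigma')+\Gamma(\sigma'\sigma)=e(P_1,P_2)=1.$$
Now (2.2) and Chebotarev's theorem finish the proof. ∎

### Counting

By Corollary 2.2 and Lemma 6.1, in each family $C_1^d$ is equidistributed among the alternating forms on $V$, subject only to the prescribed value on $h\wedge t$ when $t\in V$. By Theorem 2, Lemma 6.1(ii) and orthogonality of characters, among the $d$ with $C_1^d=0$ the form $C_2^d$ is equidistributed among *all* alternating forms on $V$.

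On a 3-dimensional space, each of the seven lines is the radical of exactly one nonzero alternating form. So we obtain the following densities, in units of $1/2048$.

| Families | $\dim V$ | $V_3^d=\langle h\rangle$ | $h\in V_3^d$ and $\dim V_3^d>1$ |
|---|---|---|---|
| the five with $V=\langle h\rangle$ | 1 | $5\cdot64$ | 0 |
| $(+,1)$ | 3 | $8+1$ | 1 |
| $(-,1)$ | 3 | $16+2$ | 2 |
| $(-,11)$ | 3 | 0 | 0 |
| $(-,17)$ | 2 | 0 | 32 |
| $(-,19)$ | 2 | 0 | 0 |
| the other six | 2 | 0 | $6\cdot16$ |

For example, in $(-,1)$ there are four possible forms $C_1^d$, each with density 16. One has radical $\langle h\rangle$ and one is zero. The zero case splits into eight cases for $C_2^d$, each with density 2.

The third column sums to 347, which proves (b).

By [Mo], the root number of $E^d$ is $(-1)^{\dim V}$. The last two columns sum to 350 over the families with $\dim V$ odd, and to 478 over all families. This proves (c).

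Finally, under (K1) and (K2), almost all twists with root number $+1$ have rank 0. For these, $V\cap\kappa(E^d(\mathbb Q))=0$, so $d\notin\mathcal S$. Together with (b) and (c), this proves (a). ∎

## References

- [BM] A. Bartel, A. Morgan, preprint on the Hasse principle in twist families, arXiv:2508.14026.
- [Ca] J. W. S. Cassels, Arithmetic on curves of genus 1, IV and VIII, *J. reine angew. Math.* 211 (1962) and 217 (1965).
- [FI] J. Friedlander, H. Iwaniec, The polynomial $X^2+Y^4$ captures its primes, *Ann. of Math.* 148 (1998).
- [FIMR] J. Friedlander, H. Iwaniec, B. Mazur, K. Rubin, The spin of prime ideals, *Invent. Math.* 193 (2013).
- [GR] S. Graham, C. Ringrose, Lower bounds for least quadratic non-residues, in *Analytic Number Theory*, Birkhäuser, 1990.
- [GS] B. Green, M. Sawhney, Primes of the form $p^2+nq^2$, arXiv:2410.04189.
- [IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.
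- [Ka] M. Kazalicki, Quadratic twists of genus one curves and Diophantine quintuples, arXiv:2209.12864.
- [Ko] P. Koymans, The 16-rank of $\mathbb Q(\sqrt{-p})$, arXiv:1809.07167.
- [KM1] P. Koymans, D. Milovic, Spins of prime ideals and the negative Pell equation $x^2-2py^2=-1$, arXiv:1611.10337.
- [KM2] P. Koymans, D. Milovic, Joint distribution of spins, arXiv:1809.09597.
- [La] A. Lachand, On the representation of friable integers by linear forms, arXiv:1609.08872.
- [Mi] D. Milovic, On the 16-rank of class groups of $\mathbb Q(\sqrt{-8p})$ for $p\equiv-1 \bmod 4$, *Geom. Funct. Anal.* 27 (2017).
- [Mil] J. S. Milne, *Arithmetic Duality Theorems*, 2nd ed., 2006.
- [Mit] T. Mitsui, Generalized prime number theorem, *Japan. J. Math.* 26 (1956).
- [Mo] P. Monsky, Generalizing the Birch–Stephens theorem I, *Math. Z.* 221 (1996).
- [No] L. Novak, Quadratic twists of genus one curves, arXiv:2401.09626.
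- [OA] OpenAI, announced 2-converse theorem (2026), as quoted in arXiv:2610.20691; see also arXiv:2611.11566 and arXiv:2612.09147.
- [PS] B. Poonen, M. Stoll, The Cassels–Tate pairing on polarized abelian varieties, *Ann. of Math.* 150 (1999).
- [Si] J. Silverman, *The Arithmetic of Elliptic Curves*, 2nd ed., Springer, 2009.
- [Sm] A. Smith, Governing fields and statistics for 4-Selmer groups and 8-class groups, arXiv:1607.07860.
- [Su] W. Sun, Sarnak's conjecture for nilsequences on arbitrary number fields and applications, *Adv. Math.* 415 (2023); arXiv:1902.09712.
- [TZ] T. Tao, T. Ziegler, Concatenation theorems for anti-Gowers-uniform functions and Host–Kra characteristic factors, *Discrete Analysis* 2016:13.
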